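\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\M}{\mathbb M}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
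\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\rank}{rank}

\title{Quantum expanders and matrix amplifications\\ of II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Farah, Jekel and Pi left open whether there is a II$_1$ factor $M$ such that $\M_2(M)$ does not embed into an ultrapower of $M$. We show that there is one. In fact, we obtain a II$_1$ factor $M$ with property (T) whose amplification $M^s$ embeds into an ultrapower of $M^t$ only when $t/s$ is an integer. The proof starts from the quantum expanders given by irreducible representations of a property (T) group. For a suitable group, we show that the dimensions of these expanders constrain all approximate representations, with computable error bounds. This step uses linearity testing and the recent internality theorem of Alekseev, Liu and Thom. An undecidability argument then yields an infinite-dimensional factor subject to the same constraints.
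\end{abstract}

\section{Introduction}

A separable II$_1$ factor $N$ embeds into the ultrapower $M^\cU$ of a II$_1$ factor $M$ (cf.\ Section~\ref{subsec:ultra}) when the joint moments of any finite tuple in $N$ can be approximated in $M$. This relation holds between any two Connes embeddable factors. By the theorem $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY20}, it does not hold between all factors. A basic question is whether it can distinguish a factor from its own matrix amplifications:
\begin{center}
\emph{Is there a II$_1$ factor $M$ such that $\M_2(M)$ does not embed into $M^\cU$?}
\end{center}
This is recorded as open by Farah, Jekel and Pi \cite[Section 1.2]{FJP23}. They prove that the theory of $M$ is not model complete whenever such an embedding exists, and they note that it does exist if $M$ is Connes embeddable, is McDuff, or has non-trivial fundamental group.

Two kinds of result come close. Popa and Vaes \cite{PV22} constructed factors $M$ for which $\M_2(M)$ does not embed into $M$ itself. Very recently, Ando and Goldbring \cite{AG26} proved that a matrix ultraproduct is not elementarily equivalent to any of its other amplifications; see also the work of Alekseev and Thom \cite{AT26}. The first result concerns exact embeddings only. The second concerns Connes embeddable factors, whose amplifications all have the same universal theory.

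We answer the question in the strongest possible form (see Theorem~\ref{thm:main}).

\begin{theoremA}
There is a separable II$_1$ factor $M$ with property (T) such that, for all $s,t>0$,
\[
M^s\text{ embeds into }(M^t)^\cU\quad\Longleftrightarrow\quad t/s\text{ is an integer}.
\]
In particular, $\M_n(M)$ does not embed into $M^\cU$ for any $n\geq2$.
\end{theoremA}

When $t/s$ is an integer, $M^t$ is a matrix algebra over $M^s$, so these embeddings exist for every factor. Theorem A says that $M$ has a size which approximate embeddings must respect, just as a matrix algebra does.

Our starting point is the observation that the irreducible finite-dimensional representations $U$ of a property (T) group form a family of quantum expanders, because one Kazhdan pair controls all the representations $U\otimes\bar U$ (cf.\ Section~\ref{subsec:T}). We take this from Brannan, Culf and Vernooij \cite{BCV25}, who prove it for discrete quantum groups, building on Margulis \cite{Mar73} and Harrow \cite{Har08}. We only need ordinary groups. For the group used here, the expansion estimate survives when the representation is twisted by arbitrary unitaries. It then forces an almost invariant subspace to have nearly the dimension of a sum of exact representations. This leads to our second result (see Lemma~\ref{lem:orbits} and Theorem~\ref{thm:dimension} for the precise formulation).

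\begin{theoremB}
Let $H$ be a finitely presented group. There are a prime $p$ and a finitely presented property (T) group $\langle S\mid\cR\rangle$ as follows. To each word $w$ in the generators of $H$ one can associate a word $z_w$ in $S$ and an integer $N_w\geq0$ such that:
\begin{enumerate}
\item[(i)] If $w$ is non-trivial in some finite quotient of $H$, then $\langle S\mid\cR\rangle$ has an irreducible representation of dimension $N_w$ in which $z_w=e^{2\pi i/p}$. Otherwise $N_w=0$.
\item[(ii)] If $u\in U(n)^S$ satisfies the relations $\cR$ up to $\delta(w,\epsilon)$ in normalised Hilbert--Schmidt norm, then $\Tr\big(1-\frac1p\sum_{k=0}^{p-1}z_w(u)^k\big)$ lies within $\epsilon n$ of a multiple of $N_w$.
\end{enumerate}
Both $z_w$ and $\delta(w,\epsilon)>0$ are computable.
\end{theoremB}

The tolerance in Theorem B is computable, whereas for suitable $H$ one cannot decide whether $N_w>0$. The trace inequalities which express Theorem B inside $\M_{N_w}$ must therefore also be consistent for some $w$ with $N_w=0$. A solution for such a word gives the factor in Theorem A.

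Several ingredients are due to others. The deepest is the theorem from the recent preprint of Alekseev, Liu and Thom \cite{ALT26} that commutants with spectral gap in matrix ultraproducts are internal, which we use as a black box. The passage from separated clusters of approximate solutions to a finite group follows Kun and Thom \cite{KT19}. To obtain the clusters, we combine the linearity test of Blum, Luby and Rubinfeld \cite{BLR93} with a Heisenberg group estimate of the kind used by Ershov and Jaikin-Zapirain \cite{EJ10}, in the spirit of local-to-global arguments for high-dimensional expanders \cite{KKL16}. The use of undecidability to produce II$_1$ factors with prescribed properties goes back to Goldbring and Hart \cite{GH24}.

Section~\ref{sec:background} collects the definitions and the results we quote. Section~\ref{sec:additive} proves a linearity test for ergodic actions of elementary matrix groups, and Section~\ref{sec:extension} applies it inside matrix ultraproducts. Theorem B is proved in Section~\ref{sec:dimension} and Theorem A in Section~\ref{sec:factor}. Section~\ref{sec:discussion} discusses what remains open.

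\section{Background}\label{sec:background}

\subsection{Ultraproducts and amplifications}\label{subsec:ultra}

We write $\Tr$ and $\tr$ for the usual and the normalised trace on $\M_n$. In a tracial von Neumann algebra $(N,\tau)$ we put $\|x\|_2=\tau(x^*x)^{1/2}$. Embeddings are unital and trace-preserving, and separability refers to the predual. For a II$_1$ factor $M$ and $t>0$, the \emph{amplification} $M^t$ is $e\M_m(M)e$, where $m\geq t$ and $e$ is a projection of normalised trace $t/m$.

Fix a free ultrafilter $\cU$ on $\N$. The \emph{tracial ultraproduct} $\prod_\cU N_\nu$ is the algebra of norm-bounded sequences modulo those with $\lim_\cU\|x_\nu\|_2=0$. The class of a sequence is written $[x_\nu]$, and a tracial ultrapower is written $N^\cU$. For a II$_1$ factor, $(M^t)^\cU\cong(M^\cU)^t$. For a group or ring $A$, we write ${}^*A$ for the set-theoretic ultrapower, which contains $A$ as the constant sequences.

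\begin{definition}
A \emph{matrix ultraproduct} is an algebra $\cM=\prod_\cU\M_{n_\nu}$. A subalgebra of $\cM$ is \emph{internal} if it equals $\prod_\cU C_\nu$ for some unital $*$-subalgebras $C_\nu\subseteq\M_{n_\nu}$.
\end{definition}

Averaging over the unitary group of $C_\nu$ shows that the relative commutant of $\prod_\cU C_\nu$ is $\prod_\cU C_\nu'$, and that its centre is $\prod_\cU Z(C_\nu)$.

\begin{theorem}[{\cite[Theorem B]{ALT26}}]\label{thm:ALT}
Let $u_1,\dots,u_m$ be unitaries in a matrix ultraproduct $\cM$, and let $C$ be their relative commutant. Suppose that for some $c>0$,
\[
c\|x-E_C(x)\|_2^2\leq\sum_{i}\|u_ix-xu_i\|_2^2\qquad(x\in\cM).
\]
Then $C$ is internal.
\end{theorem}

We allow the dimensions $n_\nu$ to be bounded, in which case the theorem is trivial.

\subsection{Property (T) and quantum expanders}\label{subsec:T}

Our reference for property (T) is \cite{BHV08}. In a unitary representation of a group $G$, we denote by $E_G$ the projection onto the invariant vectors. A group with finite generating set $S$ has \emph{property (T)} if there is $\kappa>0$ such that every vector in every unitary representation satisfies
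\begin{equation}\label{eq:kazhdan}
\|\xi-E_G\xi\|\leq\kappa^{-1}\max_{s\in S}\|s\xi-\xi\|.
\end{equation}
We then call $(S,\kappa)$ a \emph{Kazhdan pair}. Any finite generating set belongs to one. If $\pi:G\to U(N)$ is a homomorphism into a tracial von Neumann algebra, then \eqref{eq:kazhdan} for the conjugation action on $L^2(N)$ gives
\begin{equation}\label{eq:expander}
\kappa^2\|x-E_{\pi(G)'\cap N}(x)\|_2^2\leq\sum_{s\in S}\|\pi(s)x-x\pi(s)\|_2^2\qquad(x\in N).
\end{equation}
For an irreducible representation in $N=\M_n$, the expectation on the left is $\tr(x)1$. In that case \eqref{eq:expander} is the dimension-free spectral gap which makes these representations quantum expanders \cite{BCV25}. For a matrix ultraproduct $N$, it shows that Theorem~\ref{thm:ALT} applies to $\pi(G)'\cap N$.

We need a twisted form of this estimate. Let $\Gamma$ act on an abelian group $A$. Regard the character group $\hat A$ as a discrete set, with the action $g\chi=\chi\circ g^{-1}$. Then $A\rtimes\Gamma$ has a unitary representation $\rho$ on $\ell^2(\hat A)$ given by
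\[
\rho(a)|\chi\rangle=\chi(a)|\chi\rangle,\qquad\rho(g)|\chi\rangle=|g\chi\rangle\qquad(a\in A,\ g\in\Gamma).
\]

\begin{lemma}\label{lem:twisted}
Let $(S,\kappa)$ be a Kazhdan pair for $A\rtimes\Gamma$ with $S\subseteq A\cup\Gamma$. Let $U_s$, $s\in S$, be unitaries on a Hilbert space $\bigoplus_{\chi\in\hat A}\cK_\chi$. Assume that $U_s$ acts on $\cK_\chi$ as $\chi(s)$ for $s\in A$, and that $U_s\cK_\chi=\cK_{s\chi}$ for $s\in\Gamma$. If $\xi_1$ denotes the component of a vector $\xi$ at the trivial character, then
\[
\|\xi-\xi_1\|\leq\kappa^{-1}\max_{s\in S}\|U_s\xi-\xi\|.
\]
\end{lemma}

\begin{proof}
Put $\zeta=\sum_\chi\|\xi_\chi\|\,|\chi\rangle$. The triangle inequality gives $\|\rho(s)\zeta-\zeta\|\leq\|U_s\xi-\xi\|$. A vector fixed by $\rho(A)$ is supported on the trivial character, so the claim follows from \eqref{eq:kazhdan} for $\zeta$.
\end{proof}

The unitaries $U_s$ are not required to satisfy the relations of the group.

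Call a function $T:A\to\M_n$ \emph{periodic} if it is constant on the cosets of some finite-index subgroup. It then has a finite Fourier expansion $T(a)=\sum_\chi\chi(a)T_\chi$, and we identify it with the vector $\sum_\chi|\chi\rangle\otimes T_\chi$ in $\ell^2(\hat A)\otimes L^2(\M_n,\tr)$. The squared norm $\|T\|_2^2$ of this vector is the mean of $\|T(a)\|_2^2$. The representation $\rho\otimes1$ acts by $T\mapsto T(\cdot+a)$ for $a\in A$, and by $T\mapsto T(g^{-1}\,\cdot)$ for $g\in\Gamma$.

Finally, we recall a characterisation of property (T) which applies to approximate representations. Put
\[
\Delta=\frac1{4|S|}\sum_{s\in S}(1-s)^*(1-s).
\]
In any unitary representation $0\leq\Delta\leq1$, and $1-\Delta$ is a convex combination of group elements.

\begin{theorem}[Ozawa \cite{Oza16}]\label{thm:ozawa}
A group $G$ generated by a finite set $S$ has property (T) if and only if $\Delta^2-\lambda\Delta=\sum_i\xi_i^*\xi_i$ for some $\lambda\in(0,1)$ and finitely many $\xi_i\in\R G$.
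\end{theorem}

\subsection{Elementary matrix groups}

Let $R$ be a unital ring and $I$ a finite set. We view $R^I$ as column vectors, with basis $(e_i)_{i\in I}$. For $i\neq j$, the elementary matrix $x_{ij}(r)$ sends $e_j$ to $e_j+e_ir$ and fixes the other basis vectors. These matrices generate $\EL_I(R)$. With $[g,h]=ghg^{-1}h^{-1}$, we have $[x_{im}(r),x_{mj}(r')]=x_{ij}(rr')$ for distinct $i,m,j$. Moreover, $x_{ij}(r)$ commutes with $x_{i'j'}(r')$ if $j\neq i'$ and $j'\neq i$. By Whitehead's lemma, $\diag(r,r^{-1})\in\EL_2(R)$ for every unit $r$.

For disjoint finite sets $I$ and $J$, define
\[
\Gamma(I,J)=\langle x_{ij}(r):i\in I\cup J,\ j\in I,\ r\in R\rangle,\qquad G(I,J)=R^{I\cup J}\rtimes\Gamma(I,J).
\]
The subgroup $R^J$ is central in $G(I,J)$, and $\EL_J(R)$ normalises $G(I,J)$.

\begin{lemma}\label{lem:T}
If $R$ is finitely generated and $|I|\geq3$, then $G(I,J)$ and $\Gamma(I,J)$ have property (T).
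\end{lemma}

\begin{proof}
We have $G(I,J)/R^J=B\rtimes\EL_I(R)$, where $B$ is the direct sum of the column module and $|J|$ copies of the row module. The pair $(R^2\rtimes\EL_2(R),R^2)$ has relative property (T) for every finitely generated ring \cite{Kas07}. Applying this to $R$ and $R^{\mathrm{op}}$, we see that $B$ is a finite sum of subgroups with relative property (T), and so has relative property (T). Since $\EL_I(R)$ has property (T) \cite{EJ10}, so does $G(I,J)/R^J$.

The group $G(I,J)$ is perfect, by the commutator relations and $e_ir=[x_{ij}(r),e_j]$. A perfect central extension of a property (T) group has property (T) \cite[Theorem 1.7.11]{BHV08}. Finally, $\Gamma(I,J)$ is a quotient of $G(I,J)$.
\end{proof}

\subsection{Linearity testing and finite quotients}

We quote two further results.

\begin{theorem}[\cite{BLR93}]\label{thm:BLR}
Let $V$ be a finite $\Fp$-vector space and $\phi:V\to\Fp$ a function. Suppose that $\phi(v+v')\neq\phi(v)+\phi(v')$ for at most a fraction $\theta<1/6$ of all pairs. Then some linear functional differs from $\phi$ on at most a fraction $2\theta$ of $V$.
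\end{theorem}

Say that a word in the generators of a group $H$ \emph{survives} if it is non-trivial in some finite quotient of $H$. For finitely presented $H$, the surviving words are recursively enumerable.

\begin{theorem}[Slobodskoi \cite{Slo81}; see also {\cite[Section 2]{BW15}}]\label{thm:slob}
There is a finitely presented group whose set of surviving words is not recursive.
\end{theorem}

\section{A linearity test for ergodic actions}\label{sec:additive}

From now on, $H$ is a finitely presented group and $R=\Fp H$, for a prime $p$ chosen below. For $a=0,1,2$, consider the subgroups
\[
P_a=\langle x_{ij}(r):j>a,\ r\in R\rangle,\qquad Q_a=\langle x_{ij}(r):j>a,\ r\in\Fp\rangle
\]
of $\EL_4(R)$. Thus $P_0=\EL_4(R)$ and $Q_0=\SL_4(\Fp)$, and $Q_a$ is the pointwise stabiliser of $e_1,\dots,e_a$ in $Q_0$.

By Lemma~\ref{lem:T} for the ring $\Z H$, the groups $P_0$ and $P_1$ have Kazhdan pairs $(S_0,\kappa_0)$ and $(S_1,\kappa_0)$, where $S_a$ consists of generators $x_{ij}(r)$ with $j>a$, and $\kappa_0\leq1$ does not depend on $p$. We fix $p$ so that
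\[
\frac8{\kappa_0\sqrt p}\leq\eta:=10^{-3},
\]
and put $\omega=e^{2\pi i/p}$. We begin by comparing averages over $Q_a$ and over $P_a$.

\begin{lemma}\label{lem:angle}
Let $\xi$ be a $P_2$-invariant vector in a unitary representation of $P_0$. Then
\[
\|E_{Q_a}\xi-E_{P_a}\xi\|\leq\eta\|\xi\|\qquad(a=0,1).
\]
\end{lemma}

\begin{proof}
Let $a\in\{0,1\}$ and $b=a+1$. We prove the bound $\frac\eta2\|\xi\|$ for $P_b$-invariant $\xi$. This covers $a=1$. The case $a=0$ then follows by comparing $E_{Q_0}\xi=E_{Q_0}E_{Q_1}\xi$ with $E_{Q_0}E_{P_1}\xi$, and the latter with $E_{P_0}\xi$.

For $g\in Q_a$, the vector $g\xi$ depends only on $v=ge_b$; call it $\xi_v$. Then $\zeta=E_{Q_a}\xi$ is the average of $\xi_v$ over all $v\in\Fp^4$ outside the span of $e_1,\dots,e_a$. At most a fraction $1/p$ of these have $v_b=0$. For $t\neq0$, the average over those with $v_b=t$ is
\[
\zeta_t=\Big(\prod_{m\neq b}E_m\Big)\xi_{te_b},
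\]
where the commuting projections $E_m$ average over $x_{mb}(\Fp)$. The vector $\xi_{te_b}$ is $P_b$-invariant, since diagonal matrices normalise $P_b$.

Let $x=x_{ij}(r)$ with $j>b$ and $i\neq b$. It commutes with $E_m$ for $m\neq j$. Hence $\zeta_t=E_j\xi'$, where $x\xi'=\xi'$ and $\|\xi'\|\leq\|\xi\|$. Put $y=x_{jb}(1)$. The element $z=[x,y]=x_{ib}(r)$ commutes with $x$ and $y$, and $z^p=1$. We may therefore treat the eigenspaces of $z$ separately. Where $z=1$, the vector $E_j\xi'$ is fixed by $x$. On any other eigenspace, the vectors $y^k\xi'$, $0\leq k<p$, belong to distinct eigenvalues of $x$, so their average $E_j\xi'$ has norm $p^{-1/2}\|\xi'\|$. Consequently $\|x\zeta_t-\zeta_t\|\leq2p^{-1/2}\|\xi\|$, and
\[
\|x\zeta-\zeta\|\leq(2p^{-1/2}+2p^{-1})\|\xi\|\leq4p^{-1/2}\|\xi\|.
\]
Every element of $S_a$ is conjugate to such an $x$ by a signed permutation matrix in $Q_a$. As $\zeta$ is $Q_a$-invariant, \eqref{eq:kazhdan} finishes the proof.
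\end{proof}

\subsection{Additive functions}

For the rest of this section, let $P_0$ act ergodically and measure-preservingly on a probability space $(\Omega,\mu)$, which need not be standard. Let $\cF$ be the space of measurable functions $\Omega\to\Fp$ modulo null sets, with the complete metric $d(f,f')=\mu(f\neq f')$.

If $f\in\cF$ is $P_1$-invariant and $0\neq v\in\Fp^4$, put $f_v=gf$ for any $g\in Q_0$ with $ge_1=v$. This does not depend on $g$. We also put $f_0=0$ and
\[
\epsilon(f)=d(f_{e_1+e_2},f_{e_1}+f_{e_2}).
\]

\begin{definition}
A function $f\in\cF$ is \emph{additive} if it is $P_1$-invariant and $\epsilon(f)=0$. The additive functions form a subspace $K\subseteq\cF$.
\end{definition}

Write $\iota(f)\in L^2(\Omega;\R^{\Fp})$ for the function whose value at $x$ is the basis vector indexed by $f(x)$. Then $\|\iota(f)-\iota(f')\|^2=2d(f,f')$. The \emph{rounding} of $m\in L^2(\Omega;\R^{\Fp})$ is the function $f'\in\cF$ which selects a largest coordinate of $m(x)$, with ties broken by a fixed order. It is invariant under any group element fixing $m$. Wherever $f'\neq f$ we have $|m-\iota(f)|^2\geq1/2$, so
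\begin{equation}\label{eq:round}
d(f,f')\leq2\|m-\iota(f)\|^2\qquad(f\in\cF).
\end{equation}

\begin{proposition}\label{prop:test}
Let $f\in\cF$ be $P_1$-invariant.
\begin{enumerate}
\item[(i)] If $\epsilon(f)\leq1/200$, then $d(f,K)\leq8\epsilon(f)$.
\item[(ii)] If $f\in K$, then $v\mapsto f_v$ is linear, and either $f=0$ or $d(f,0)>1/3$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Write $\epsilon=\epsilon(f)$. It suffices to find a $P_1$-invariant $f'$ with $d(f,f')\leq4\epsilon$ and $\epsilon(f')\leq\epsilon/2$, since iteration then gives a Cauchy sequence with limit in $K$.

The upper left copy of $\SL_2(\Fp)$ normalises $P_2$. Hence $f_v$ is $P_2$-invariant for $v$ in the span of $e_1,e_2$, and so is the set $B=\{f_{e_1+e_2}\neq f_{e_1}+f_{e_2}\}$. The function $\beta=E_{Q_0}1_B$ records, at each $x\in\Omega$, the fraction of linearly independent pairs $(v,v')$ with $f_{v+v'}(x)\neq f_v(x)+f_{v'}(x)$. By ergodicity and Lemma~\ref{lem:angle}, $\|\beta-\epsilon\|^2\leq\eta^2\epsilon$. So the $Q_0$-invariant set $\Omega_0=\{\beta\leq1/100\}$ satisfies
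\[
\mu(\Omega\setminus\Omega_0)\leq200^2\eta^2\epsilon.
\]
Less than a fraction $1/100$ of all pairs are linearly dependent. Thus, for $x\in\Omega_0$, Theorem~\ref{thm:BLR} gives a linear functional $\lambda_x$ which differs from $v\mapsto f_v(x)$ on at most a fraction $1/25$ of $\Fp^4$. It is unique, so $\lambda_{gx}(gv)=\lambda_x(v)$ for $g\in Q_0$.

Now consider
\[
\xi=\iota(f_{e_1+e_2}-f_{e_2})-\iota(f),\qquad m=\iota(f)+E_{Q_1}\xi,\qquad m'=\iota(f)+E_{P_1}\xi.
\]
The vector $\xi$ is $P_2$-invariant and $\|\xi\|^2=2\epsilon$. Hence $\|m-m'\|^2\leq2\eta^2\epsilon$ by Lemma~\ref{lem:angle}. Let $f'$ be the rounding of $m'$. It is $P_1$-invariant, and $d(f,f')\leq4\epsilon$ by \eqref{eq:round}.

The vector $m(x)$ is the distribution of $f_{e_1+v}(x)-f_v(x)$ for uniformly random $v\notin\Fp e_1$. For $x\in\Omega_0$, it gives mass at least $9/10$ to $\lambda_x(e_1)$. If also $f'(x)\neq\lambda_x(e_1)$, then $|m(x)-m'(x)|^2\geq1/4$. Therefore $f'(x)=\lambda_x(e_1)$ outside a set of measure at most $(200^2+8)\eta^2\epsilon$. By equivariance, the same holds for the equation $f'_v(x)=\lambda_x(v)$, for each $v$. Since $\lambda_x$ is linear,
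\[
\epsilon(f')\leq3(200^2+8)\eta^2\epsilon\leq\epsilon/2.
\]

(ii) With $\epsilon=0$, the argument above gives $f_v(x)=\lambda_x(v)$ almost everywhere. Let $\alpha=d(f,0)$ and $\gamma=E_{Q_0}1_{\{f\neq0\}}$. Then $\gamma(x)$ is the fraction of non-zero vectors on which $\lambda_x$ does not vanish, so it is $0$ or at least $1/2$. Ergodicity and Lemma~\ref{lem:angle} give
\[
\alpha/2\leq\|\gamma\|^2=\alpha^2+\|\gamma-\alpha\|^2\leq\alpha^2+\eta^2\alpha.
\]
Hence $\alpha=0$ or $\alpha\geq1/2-\eta^2$.
\end{proof}

Fix $g_1,g_2\in Q_0$ with $g_1e_1=e_2$ and $g_2e_1=e_1+e_2$. Then $K$ is the zero set of the function
\[
\err(f)=d(g_2f,f+g_1f)+\sum_{s\in S_1}d(sf,f)\qquad(f\in\cF),
\]
which involves only finitely many group elements.

\begin{corollary}\label{cor:test}
There is $\epsilon_0>0$ such that $\err(f)\leq\epsilon_0$ implies $d(f,K)<1/100$.
\end{corollary}

\begin{proof}
Let $f'$ be the rounding of $E_{P_1}\iota(f)$. By \eqref{eq:kazhdan} and \eqref{eq:round}, $d(f,f')\leq4\kappa_0^{-2}\err(f)$. Since $\epsilon(f')\leq\err(f)+3d(f,f')$, we can apply Proposition~\ref{prop:test}(i) to $f'$.
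\end{proof}

\subsection{The module structure}

For $h\in H$, put $D_h=\diag(h,1,h^{-1},1)\in P_0$.

\begin{lemma}\label{lem:module}
The formula $h\cdot f=D_hf$ makes $K$ a left $R$-module. The homomorphism
\[
\Sigma:K^4\to\cF,\qquad\Sigma(f^1,f^2,f^3,f^4)=\sum_i(f^i)_{e_i},
\]
is $\EL_4(R)$-equivariant.
\end{lemma}

\begin{proof}
Let $f\in K$. Since $D_h$ normalises $P_1$, the function $D_hf$ is $P_1$-invariant. It equals $\diag(h,h,h^{-1},h^{-1})f$, because $\diag(1,h,1,h^{-1})\in P_1$. The matrix $\diag(h,h,h^{-1},h^{-1})$ commutes with the upper left $\SL_2(\Fp)$, so $D_hf\in K$. Moreover, $D_{hh'}^{-1}D_hD_{h'}=\diag(1,1,[h,h'],1)$ lies in $P_1$, since
\[
\diag([h,h'],1)=\diag(h,h^{-1})\diag(h',h'^{-1})\diag((h'h)^{-1},h'h)\in\EL_2(R).
\]
Thus $H$ acts linearly on $K$.

As $f_v$ is linear in both $f$ and $v$, the map $\Sigma$ is $Q_0$-equivariant. The group $\EL_4(R)$ is generated by $Q_0$ and the matrices $x_{21}(h)$, $h\in H$. The latter fix $f_{e_i}$ for $i\neq1$, because $f_{e_i}$ is fixed by all $x_{mj}(r)$ with $j\neq i$. It remains to compute $x_{21}(h)f$. Let $g\in Q_0$ send $e_1$ to $e_2$ and $e_2$ to $-e_1$, and fix $e_3,e_4$. Then $D=gD_hg^{-1}=\diag(1,h,h^{-1},1)$ lies in $P_1$, and $x_{21}(h)=Dx_{21}(1)D^{-1}$. Hence
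\[
x_{21}(h)f=Df_{e_1+e_2}=Df+Dgf=f+gD_hf=f_{e_1}+(h\cdot f)_{e_2}.\qedhere
\]
\end{proof}

\section{Internal extensions in matrix ultraproducts}\label{sec:extension}

We now introduce the group behind Theorem B. Put
\[
A=R^{\{0,1,\dots,7\}},\qquad\Gamma=\Gamma(\{1,\dots,7\},\{0\}),\qquad G=A\rtimes\Gamma.
\]
It has property (T) by Lemma~\ref{lem:T}, and $e_0R$ is central in it. In this section we show that a homomorphism from $G$ into a matrix ultraproduct $\cM=\prod_\cU\M_{n_\nu}$ can be represented on $A$ by maps whose errors tend to zero uniformly over $A$.

\begin{definition}
Let $A'\leq A$ be invariant under $\Gamma'\leq\Gamma$, and let $\pi:A'\rtimes\Gamma'\to U(\cM)$ be a homomorphism. An \emph{internal extension} of $\pi$ for $(A',\Gamma')$ is a homomorphism $\sigma:{}^*A'\to U(\cM)$ such that:
\begin{itemize}
\item $\sigma([a_\nu])=[\sigma_\nu(a_\nu)]$ for some periodic functions $\sigma_\nu:A'\to U(n_\nu)$;
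\item $\sigma(a)=\pi(a)$ for $a\in A'$;
\item $\pi(g)\sigma(a)\pi(g)^*=\sigma(ga)$ for $g\in\Gamma'$ and $a\in{}^*A'$.
\end{itemize}
\end{definition}

An identity holds for all $a\in{}^*A'$ precisely when its error at level $\nu$ tends to zero along $\cU$, uniformly in $a\in A'$. We use this without further comment.

\begin{lemma}\label{lem:unique}
If $A'\rtimes\Gamma'$ has property (T), then $\pi$ has at most one internal extension for $(A',\Gamma')$.
\end{lemma}

\begin{proof}
Given two extensions $\sigma$ and $\sigma'$, put $T_\nu(a)=\sigma_\nu(a)\sigma'_\nu(a)^*$. As both are homomorphisms, for every $b=[b_\nu]\in{}^*A'$ we have
\begin{equation}\label{eq:shift}
\lim_\cU\|T_\nu(\cdot+b_\nu)-T_\nu\|_2=\|\sigma(b)-\sigma'(b)\|_2.
\end{equation}
This vanishes for $b\in A'$. If $g\in\Gamma'$ and $\pi(g)=[u_\nu]$ with $u_\nu$ unitary, then equivariance gives $\lim_\cU\|u_\nu T_\nu(g^{-1}\,\cdot)u_\nu^*-T_\nu\|_2=0$. By Lemma~\ref{lem:twisted}, the distance from $T_\nu$ to the constant functions tends to zero. So \eqref{eq:shift} vanishes for all $b$.
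\end{proof}

\subsection{Four coordinates}

Let $J\subseteq\{1,\dots,7\}$ have four elements, and let $I$ be its complement. The subgroup $L=G(I,J)$ of $G$ has property (T), and hence so does $G_J=L\rtimes\EL_J(R)\leq G$.

\begin{proposition}\label{prop:four}
Every homomorphism $\pi:G_J\to U(\cM)$ has an internal extension for $(R^J,\EL_J(R))$.
\end{proposition}

\begin{proof}
We may take $J=\{1,2,3,4\}$. In the first three steps we assume that $\pi(G_J)'\cap\cM=\C1$.

\medskip\noindent\emph{Step 1: an ergodic action.}
Let $\cD$ be the centre of $\pi(L)'\cap\cM$. By Theorem~\ref{thm:ALT}, $\cD=\prod_\cU\cD_\nu$ for abelian subalgebras $\cD_\nu\subseteq\M_{n_\nu}$. Since $R^J$ is central in $L$, we have $\pi(R^J)\subseteq\cD$. The group $P_0=\EL_J(R)$ normalises $L$, so it acts on $\cD$ by conjugation. A fixed element commutes with $\pi(G_J)$, and is therefore scalar. Thus Section~\ref{sec:additive} applies to $\cD=L^\infty(\Omega,\mu)$, where $\Omega$ is the Gelfand spectrum.

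The map $f\mapsto\omega^f$ identifies $\cF$ with $\{u\in\cD:u^p=1\}$. Define finite metric groups $\cF_\nu$ from $\cD_\nu$ in the same way. Then $\cF$ is their metric ultraproduct: each element has a representing sequence, and $d([f_\nu],[f'_\nu])=\lim_\cU d(f_\nu,f'_\nu)$. Each $g\in P_0$ acts on $\cF$ through a sequence of maps $\cF_\nu\to\cF_\nu$, obtained by conjugating with a representative of $\pi(g)$ and choosing a nearest element of $\cF_\nu$. Hence there are functions $\err_\nu\geq0$ on $\cF_\nu$ such that $\err([f_\nu])=\lim_\cU\err_\nu(f_\nu)$ for every sequence.

\medskip\noindent\emph{Step 2: finite modules.}
Let $Y_\nu=\{f\in\cF_\nu:\err_\nu(f)\leq\epsilon_0\}$. By Corollary~\ref{cor:test} and Proposition~\ref{prop:test}(ii), for $\cU$-almost all $\nu$ any two points of $Y_\nu$ are at distance less than $1/20$ or greater than $1/4$. Being at distance less than $1/20$ is then an equivalence relation on $Y_\nu$. Form $K_\nu$ by choosing a minimiser of $\err_\nu$ in each class.

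Let $f_\nu\in K_\nu$. There is $[f'_\nu]\in K$ within $1/100$ of $[f_\nu]$. For almost all $\nu$, the point $f'_\nu$ lies in the class of $f_\nu$, so $\err_\nu(f_\nu)\leq\err_\nu(f'_\nu)$. Hence $[f_\nu]\in K$. Conversely, any element of $K$ is within $1/20$ of such an $[f_\nu]$, and so equals it by Proposition~\ref{prop:test}(ii). Since $K_\nu$ is $1/4$-separated, this identifies $K$ with the \emph{set-theoretic} ultraproduct of the finite sets $K_\nu$.

Addition, negation and the action of each generator of $H$ on $K$ are induced by operations on $K_\nu$: apply the corresponding map on $\cF_\nu$, and choose a nearest point of $K_\nu$. Because $H$ is finitely presented, being an $R$-module is expressed by finitely many identities in these operations. By Lemma~\ref{lem:module} and \L o\'s's theorem, $K_\nu$ is an $R$-module for almost all $\nu$.

\medskip\noindent\emph{Step 3: the extension.}
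Write $\pi(e_1)=\omega^f$. Then $f$ is $P_1$-invariant and $\omega^{f_v}=\pi(v)$, so $f\in K$. Write $f=[f_\nu]$ with $f_\nu\in K_\nu$. The map
\[
\phi:{}^*R\to K,\qquad\phi([r_\nu])=[r_\nu\cdot f_\nu],
\]
is a homomorphism of left $R$-modules. By Lemma~\ref{lem:module},
\[
\sigma(r_1,\dots,r_4)=\omega^{\Sigma(\phi(r_1),\dots,\phi(r_4))}
\]
is an equivariant homomorphism on ${}^*R^J$. At level $\nu$ it depends only on $(r_i\cdot f_\nu)_i\in K_\nu^4$, so it is represented by periodic functions. It agrees with $\pi$ at $e_1$. It therefore agrees with $\pi$ on $R^J$, which is generated by the orbit of $e_1$.

\medskip\noindent\emph{Step 4: the general case.}
Fix a Kazhdan pair $(S_J,\kappa)$ for $G_J$ such that $S_J$ contains $e_1$ and $S_0$. For a tuple $u\in U(n)^{S_J}$, let $\ell(u)\in[0,4]$ be the infimum, over periodic $\sigma:R^J\to U(n)$, of the supremum of the numbers
\[
\|\sigma(a+b)-\sigma(a)\sigma(b)\|_2^2,\qquad\|u_s\sigma(a)u_s^*-\sigma(sa)\|_2^2,\qquad\|\sigma(e_1)-u_{e_1}\|_2^2,
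\]
where $a,b\in R^J$ and $s\in S_0$. If unitary tuples $u_\nu$ represent $\pi|_{S_J}$, then an internal extension exists if and only if $\lim_\cU\ell(u_\nu)=0$. On a direct sum, $\ell$ is at most the dimension-weighted average of its values on the summands.

By Theorem~\ref{thm:ALT}, $\pi(G_J)'\cap\cM=\prod_\cU C_\nu$, and we may choose the entries of $u_\nu$ in $C_\nu'$. A partition of unity into minimal projections of $C_\nu$ splits $u_\nu$ into blocks. Enumerate the relations of $G_J$. Call a block $u$ \emph{$m$-good} if it satisfies the first $m$ relations up to $1/m$, and
\begin{equation}\label{eq:good}
\kappa^2\|x\|_2^2\leq\sum_{s\in S_J}\|u_sx-xu_s\|_2^2+\frac1m
\end{equation}
for every traceless contraction $x$. Here norms are normalised in the block.

For each $m$, the total weight of the blocks which are not $m$-good tends to zero along $\cU$. For the relations, this is Markov's inequality. For \eqref{eq:good}, choose a violating $x$ in each block that has one, and $x=0$ in the others. The direct sum is orthogonal to $C_\nu$, since elements of $C_\nu$ compress to scalars on each block. Applying \eqref{eq:expander} to the resulting element of $\cM$ shows that the violating blocks have weight tending to zero.

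Suppose that $\lim_\cU\ell(u_\nu)>2c>0$. For almost all $\nu$, the blocks with $\ell\geq c$ then have weight at least $c/4$. We can thus select $m_\nu$-good blocks with $\ell\geq c$, where $m_\nu\to\infty$ along $\cU$. They define a homomorphism of $G_J$ into another matrix ultraproduct, with no internal extension. By \eqref{eq:good}, its relative commutant is trivial. This contradicts Steps 1--3.
\end{proof}

\subsection{All coordinates}

Uniqueness lets us glue these extensions and recover the central coordinate.

\begin{theorem}\label{thm:extension}
Every homomorphism $\pi:G\to U(\cM)$ has an internal extension for $(A,\Gamma)$.
\end{theorem}

\begin{proof}
Proposition~\ref{prop:four} gives an extension $\sigma^J$ for each four-element set $J\subseteq\{1,\dots,7\}$. If $|J\cap J'|=3$, then $\sigma^J$ and $\sigma^{J'}$ agree on ${}^*R^{J\cap J'}$, by Lemmas~\ref{lem:T} and~\ref{lem:unique}. Exchanging one element at a time, we see that
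\[
\sigma_i(r)=\sigma^J(e_ir)\qquad(1\leq i\leq7,\ r\in{}^*R)
\]
does not depend on $J\ni i$. Any three indices lie in a common $J$. Hence the $\sigma_i$ commute with each other, and their product is $\EL_7(R)$-equivariant.

Let $i\neq j$ be non-zero indices and $s\in R$. Choose a three-element set $J_0\subseteq\{1,\dots,7\}$ containing $i$ but not $j$. The element $x_{0j}(s)$ centralises $R^{J_0}\rtimes\EL_{J_0}(R)$. By Lemma~\ref{lem:unique}, conjugation by $\pi(x_{0j}(s))$ fixes the internal extension for that group. In particular, it fixes $\sigma_i$.

Put $c_j(s,r)=[\pi(x_{0j}(s)),\sigma_j(r)]$. Conjugating $\sigma_j(r)$ by the two sides of
\[
x_{0i}(1)x_{ij}(s)=x_{0j}(s)x_{ij}(s)x_{0i}(1)
\]
gives
\[
c_i(1,sr)\,\sigma_i(sr)\sigma_j(r)=c_j(s,r)\,\sigma_j(r)\sigma_i(sr).
\]
So $c_i(1,sr)=c_j(s,r)$. Taking $s=1$ shows that $\sigma_0(r):=c_m(1,r)$ is independent of $m$, and then
\begin{equation}\label{eq:centre}
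\pi(x_{0j}(s))\,\sigma_j(r)\,\pi(x_{0j}(s))^*=\sigma_0(sr)\sigma_j(r).
\end{equation}
Given $\sigma_i$ with $i\neq0$, or a generator $x_{ij}(s)$ of $\Gamma$, choose $m$ different from the indices involved. The formula $\sigma_0=c_m(1,\cdot)$ then shows that $\sigma_0$ commutes with $\sigma_i$ and with $\pi(x_{ij}(s))$. By \eqref{eq:centre} with $s=1$, the map $\sigma_0$ is a homomorphism, and $\sigma_0(r)=\pi(e_0r)$ for $r\in R$. Hence
\[
\sigma(r_0,\dots,r_7)=\sigma_0(r_0)\cdots\sigma_7(r_7)
\]
is a $\Gamma$-equivariant homomorphism extending $\pi|_A$. It is internal, because products and conjugates of periodic functions are periodic.
\end{proof}

\section{Dimensions of approximate representations}\label{sec:dimension}

In this section we prove Theorem B. Fix a finite symmetric generating set of $H$. Choose a Kazhdan pair $(S,\kappa)$ for $G$, with $\kappa$ rational and $S\subseteq(A\cup\Gamma)\setminus\{1\}$, such that $S$ contains $e_1$, $x_{01}(1)$ and the matrices $D_h$ for the generators $h\neq1$. Let $F$ be the free group on $S$.

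For a non-empty word $w=h_1\cdots h_m$ in these generators, define
\[
z_w=\big[x_{01}(1),[D_{h_1}\cdots D_{h_m},e_1]\big]\in F,\qquad\Pi_w=1-\frac1p\sum_{k=0}^{p-1}z_w^k\in\C F.
\]
The word $z_w$ has length at most $10|w|$, and it represents the central element $e_0(w-1)$ of $G$. If $w$ survives, let $m_w$ be the least dimension of a finite right $R$-module on which $w$ acts non-trivially, and put $N_w=p^{7m_w}$. Otherwise put $N_w=0$.

\begin{lemma}\label{lem:orbits}
Let $O_w=\{\chi\in\hat A:\chi(e_0(w-1))\neq1\}$. Every finite $\Gamma$-orbit in $O_w$ has cardinality in $N_w\Z$. If $w$ survives, then $G$ has an irreducible representation of dimension $N_w$ in which $z_w=\omega$.
\end{lemma}

\begin{proof}
The dual $\hat R$ is a right $R$-module via $(\phi s)(r)=\phi(sr)$. Write $\chi=(\phi_0,\dots,\phi_7)\in\hat R^8$, and let $V=\phi_0R$. The group $\Gamma$ fixes $\phi_0$. Its subgroup $\langle x_{0j}(s):j\geq1,\ s\in R\rangle$ translates $(\phi_1,\dots,\phi_7)$ by arbitrary elements of $V^7$. So if the orbit of $\chi$ is finite, then $V$ is finite and $|V|^7$ divides the size of the orbit. If $\chi\in O_w$, then $\phi_0w\neq\phi_0$. Hence $w$ survives and $\dim V\geq m_w$, which proves the first claim.

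Now let $W$ be a module of dimension $m_w$ on which $w$ acts non-trivially. Choose $y\in W$ and $\psi\in\hat W$ with $\psi(y(w-1))=\omega$, and put $\phi_0(r)=\psi(yr)$. Then $V=\phi_0R$ is a quotient of $yR$ on which $w$ acts non-trivially, so $\dim V=m_w$. The set $\{\phi_0\}\times V^7$ is a $\Gamma$-orbit of size $N_w$. The restriction of $\rho$ to its span is irreducible, because $A$ separates its points. There $z_w$ acts as $\omega$.
\end{proof}

\subsection{Almost intertwiners}

Let $u=(u_s)_{s\in S}$ be a tuple of unitaries in a tracial von Neumann algebra. We write $x(u)$ for the value of $x\in\C F$ at $u$. Given a finite set $\cR\subseteq F$ of relations of $G$, put
\[
\df(u)=\max_{r\in\cR}\|r(u)-1\|_2.
\]

For $u\in U(n)^S$, define unitaries on $\ell^2(\hat A)\otimes\C^n$ by
\[
V_s=\rho(s)\otimes1\quad(s\in S\cap A),\qquad V_s=\rho(s)\otimes u_s\quad(s\in S\cap\Gamma).
\]
For $r\in F$ we have $r(V)=\rho(r)\otimes r^\circ(u)$, where $r^\circ$ is obtained by deleting the letters from $A$. If $r$ is a relation of $G$, so is $r^\circ$. Also, $z_w^\circ=1$ in $F$.

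We view a periodic function $T:A\to\M_n$ as the operator $\xi\mapsto\sum_\chi|\chi\rangle\otimes T_\chi\xi$ from $\C^n$ to $\ell^2(\hat A)\otimes\C^n$. Then $T^*T$ is the mean of $T(a)^*T(a)$. For operators on or between these two spaces we put $\|X\|_2^2=\frac1n\Tr(X^*X)$, which agrees with our earlier notation. The formula
\[
\theta(s)T=V_sTu_s^*
\]
defines a unitary representation $\theta$ of $F$, which preserves the set of periodic functions with values in the contractions.

Below, $C$ denotes a constant which depends only on $G$, $S$ and $\cR$, and which may increase from line to line. Theorem~\ref{thm:extension} gives no effective bounds, but the next lemma needs it at only one fixed accuracy.

\begin{lemma}\label{lem:intertwiner}
There are a finite set $\cR$ of relations of $G$ and a number $\delta_0\in(0,1)$ such that $\langle S\mid\cR\rangle$ has property (T), and the following holds. If $u\in U(n)^S$ and $\df(u)\leq\delta$ with $0<\delta\leq\delta_0$, then there is a contraction-valued periodic function $T$ with
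\[
\|T\|_2^2\geq1/2,\qquad\|\theta(s)T-T\|_2\leq C\delta^{1/2}\quad(s\in S).
\]
\end{lemma}

\begin{proof}
Lift the identity of Theorem~\ref{thm:ozawa} for $G$ to $\R F$. The two sides then differ by a finite linear combination of terms $g(r-1)$, where $g\in F$ and $r$ is a relation of $G$. Put all these $r$, and the words $r^\circ$, into $\cR$. Then $\langle S\mid\cR\rangle$ has property (T). For such $r$ and contraction-valued $T$, we have $\|\theta(r)T-T\|_2\leq2\delta$. Therefore
\begin{equation}\label{eq:sos}
\langle\theta(\Delta)^2T,T\rangle\geq\lambda\langle\theta(\Delta)T,T\rangle-C\delta.
\end{equation}

We claim that, after enlarging $\cR$ and taking $\delta_0$ small, there is always a periodic $T_0:A\to U(n)$ with $\langle\theta(\Delta)T_0,T_0\rangle\leq\lambda/8$. If not, a sequence of counterexamples for growing $\cR$ and shrinking $\delta_0$ would define a homomorphism from $G$ into a matrix ultraproduct. The functions $\sigma_\nu$ given by Theorem~\ref{thm:extension} satisfy $\lim_\cU\|\theta(s)\sigma_\nu-\sigma_\nu\|_2=0$ for all $s\in S$. This is a contradiction.

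Put $T_m=\theta(1-\Delta)^mT_0$ and $\beta_m=\langle\theta(\Delta)T_m,T_m\rangle$. Each $T_m$ is contraction-valued. From $0\leq\theta(\Delta)\leq1$ and \eqref{eq:sos}, we get
\[
\beta_{m+1}\leq\beta_m-\langle\theta(\Delta)^2T_m,T_m\rangle\leq(1-\lambda)\beta_m+C\delta,\qquad\|T_{m+1}\|_2^2\geq\|T_m\|_2^2-2\beta_m.
\]
Hence $\beta_m\leq(1-\lambda)^m\lambda/8+C\delta$ and $\|T_m\|_2^2\geq3/4-Cm\delta$. For $m=\lceil\delta^{-1/2}\rceil$ we have $\beta_m\leq C\delta$. After decreasing $\delta_0$, the function $T=T_m$ has both properties.
\end{proof}

We fix this set $\cR$ for the rest of the paper.

\subsection{Counting multiplicities}

We now use expansion to show that the singular values of an almost intertwiner occur with multiplicities close to those prescribed by Lemma~\ref{lem:orbits}. The random threshold in the proof is a device of Connes \cite{Con76}.

\begin{proposition}\label{prop:corner}
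Let $u\in U(n)^S$ and $\df(u)\leq\delta$ with $0<\delta\leq\delta_0$. For every $w$, there is a projection $q\in\M_n$ such that $\tr q\geq1/(4p)$ and
\[
\sum_{s\in S}\|qu_s-u_sq\|_2^2\leq C\delta^{1/2},\qquad\dist\big(\Tr(q\Pi_w(u)),N_w\Z\big)\leq C|w|\delta^{1/2}n.
\]
\end{proposition}

\begin{proof}
Put $\epsilon=\delta^{1/2}$, and take $T$ from Lemma~\ref{lem:intertwiner}. The spectral projections of $\rho(z_w)\otimes1$ commute with all $V_s$. After multiplying $T$ by one of them, we have a contraction with
\[
\|T\|_2^2\geq\frac1{2p},\qquad\|V_sTu_s^*-T\|_2\leq C\epsilon,\qquad(\rho(z_w)\otimes1)T=\omega^kT
\]
for some $0\leq k<p$. Since $z_w(V)=\rho(z_w)\otimes1$, it follows that
\begin{equation}\label{eq:phase}
\|T(z_w(u)-\omega^k)\|_2\leq C|w|\epsilon.
\end{equation}
The positive contractions $a=T^*T$ and $b=TT^*$ satisfy
\[
\|u_sau_s^*-a\|_2\leq C\epsilon,\qquad\|V_sbV_s^*-b\|_2\leq C\epsilon.
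\]

Choose $t$ uniformly in $[\frac1{8p},\frac1{4p}]$, and let $q=1_{(t,1]}(a)$. Then $\tr q\geq\tr a-t\geq1/(4p)$. In an eigenbasis of $a$, with eigenvalues $\alpha_i$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:commute}
\mathbb E\|qu_s-u_sq\|_2^2\leq\frac{8p}n\sum_{i,j}|(u_s)_{ij}|^2|\alpha_i-\alpha_j|\leq8p\|au_s-u_sa\|_2\leq C\epsilon.
\end{equation}
Since $q\leq8pa$, \eqref{eq:phase} gives $\|q(z_w(u)-\omega^k)\|_2\leq C|w|\epsilon$. So $\Tr(q\Pi_w(u))$ is within $C|w|\epsilon n$ of $0$ if $k=0$, and of $\rank q$ if $k\neq0$. For $k\neq0$, we shall prove that
\begin{equation}\label{eq:rank}
\mathbb E\dist(\rank q,N_w\Z)\leq C\epsilon n.
\end{equation}
By Markov's inequality, some value of $t$ then gives the required projection.

Let $k\neq0$, so that the blocks $b_{\chi\chi'}=T_\chi T_{\chi'}^*$ vanish unless $\chi,\chi'\in O_w$. Grade the Hilbert--Schmidt operators on $\ell^2(\hat A)\otimes\C^n$ by giving the block $(\chi,\chi')$ degree $\chi\overline{\chi'}$. Lemma~\ref{lem:twisted}, applied to conjugation by the $V_s$, yields
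\begin{equation}\label{eq:diagonal}
\Big\|b-\bigoplus_\chi b_{\chi\chi}\Big\|_2\leq C\epsilon.
\end{equation}
Let $\gamma_\chi\in\R^n$ list the eigenvalues of $b_{\chi\chi}$ in decreasing order. For $s\in S\cap\Gamma$, the block of $V_sbV_s^*$ at $(s\chi,s\chi)$ is unitarily conjugate to $b_{\chi\chi}$. By the Hoffman--Wielandt inequality,
\[
\sum_\chi|\gamma_{s\chi}-\gamma_\chi|^2\leq C\epsilon^2n.
\]
Apply \eqref{eq:kazhdan} to $\gamma\in\ell^2(O_w;\R^n)$, with $G$ acting through $\Gamma$ by permutations. The vector $\gamma'=E_\Gamma\gamma$ is within $C\epsilon\sqrt n$ of $\gamma$. It has non-negative entries, is constant on orbits, and vanishes on infinite orbits. By Lemma~\ref{lem:orbits}, the number of its entries exceeding $t$ lies in $N_w\Z$.

The operators $a$ and $b$ have the same non-zero eigenvalues. By \eqref{eq:diagonal} and Hoffman--Wielandt, we can pad the lists $\alpha$ and $\gamma'$ with zeros and order them so that $|\alpha-\gamma'|\leq C\epsilon\sqrt n$. Both lists have Euclidean norm at most $\sqrt n$. The probability that $t$ separates $\alpha_i$ from $\gamma'_i$ is at most $(8p)^2|\alpha_i-\gamma'_i|(\alpha_i+\gamma'_i)$. Summing over $i$ and using Cauchy--Schwarz gives \eqref{eq:rank}.
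\end{proof}

Repeating this on the complementary corner proves Theorem B.

\begin{theorem}\label{thm:dimension}
From a word $w$ and a rational $\epsilon>0$, one can compute a rational $\delta(w,\epsilon)>0$ such that, for all $n$ and all $u\in U(n)^S$,
\[
\df(u)\leq\delta(w,\epsilon)\quad\Longrightarrow\quad\dist(\Tr\Pi_w(u),N_w\Z)\leq\epsilon n.
\]
\end{theorem}

\begin{proof}
Let $c=1-1/(4p)$. By recursion on $m$, we compute $\delta_m(w,\epsilon)$ for which the distance is at most $(\epsilon+2c^m)n$. We may take $\delta_0(w,\epsilon)$ to be the constant $\delta_0$, since $\|\Pi_w(u)\|\leq2$.

Suppose that $\df(u)\leq\delta\leq\delta_0$, and take $q$ from Proposition~\ref{prop:corner}. Let $u'_s$ be a unitary commuting with $q$ in a polar decomposition of $qu_sq+(1-q)u_s(1-q)$. Then
\[
\|u'_s-u_s\|_2\leq2\|qu_s-u_sq\|_2\leq C\delta^{1/4}.
\]
Hence $\df(u')\leq C\delta^{1/4}$ and $\|\Pi_w(u')-\Pi_w(u)\|_2\leq C|w|\delta^{1/4}$. Let $u''$ be the restriction of $u'$ to the range of $1-q$, which has dimension $n'\leq cn$. Then
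\[
\dist(\Tr\Pi_w(u),N_w\Z)\leq C|w|\delta^{1/4}n+\dist(\Tr\Pi_w(u''),N_w\Z).
\]
If $n'\leq\epsilon n/4$, the last term is at most $\epsilon n/2$. Otherwise $\df(u'')\leq2C\epsilon^{-1/2}\delta^{1/4}$. We may therefore take for $\delta_{m+1}(w,\epsilon)$ any positive rational $\delta\leq\delta_0$ with
\[
C|w|\delta^{1/4}\leq\epsilon/2,\qquad2C\epsilon^{-1/2}\delta^{1/4}\leq\delta_m(w,\epsilon/2).
\]
The recursion is computable because $C$ and $\delta_0$ are two fixed numbers, which we may take to be rational. Finally, put $\delta(w,\epsilon)=\delta_m(w,\epsilon/2)$ for the least $m$ with $2c^m\leq\epsilon/2$.
\end{proof}

\section{A factor with no proper approximate amplifications}\label{sec:factor}

We now take for $H$ the group of Theorem~\ref{thm:slob}. Our aim is to list properties of the quantum expanders in Lemma~\ref{lem:orbits} without mentioning their dimension.

Let $X$ be the compact space of all functions from $F$ to the closed unit disc. Each $\tau\in X$ extends linearly to $\ell^1(F)$, and we put $\tau_m=\tr\otimes\tau$ on $\M_m(\ell^1(F))$.

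\begin{definition}
Let $\cT_w$ be the set of $\tau\in X$ with the following properties.
\begin{enumerate}
\item[(1)] $\tau$ is a tracial state on $\C F$, with $\tau(r)=1$ for $r\in\cR$ and $\tau(z_w)=\omega$.
\item[(2)] For all $x\in\Q[i]F$,
\[
\kappa^2\big(\tau(x^*x)-|\tau(x)|^2\big)\leq\sum_{s\in S}\tau\big((sx-xs)^*(sx-xs)\big).
\]
\item[(3)] For all $m,k\geq1$ and all self-adjoint $y_s\in\M_m(\Q[i]F)$, the tuple $v=(e^{iy_s})_{s\in S}$ satisfies
\[
\max_{r\in\cR}\big(2-2\operatorname{Re}\tau_m(r(v))\big)\geq\delta(w,1/k)^2\quad\text{or}\quad\dist\big(m\tau_m(\Pi_w(v)),\Z\big)\leq\frac mk.
\]
\end{enumerate}
\end{definition}

For a tracial state $\tau$, the maximum in (3) is $\df(v)^2$.

\begin{lemma}\label{lem:word}
There is a word $w$ which does not survive and for which $\cT_w\neq\varnothing$.
\end{lemma}

\begin{proof}
Suppose first that $w$ survives, and let $\tau$ be the normalised character of the irreducible representation in Lemma~\ref{lem:orbits}. It satisfies (1). Condition (2) is the quantum expander inequality \eqref{eq:expander}. Condition (3) is Theorem~\ref{thm:dimension} for $n=mN_w$, divided by $N_w$. So $\cT_w\neq\varnothing$.

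Next, the set of $w$ with $\cT_w=\varnothing$ is recursively enumerable. Indeed, conditions (1)--(3) can be listed as a sequence of inequalities $\Phi_j(\tau)\leq0$, where the $\Phi_j:X\to\R$ are continuous and computable uniformly in $w$ and $j$. For (3), we use that the exponential series converges effectively in $\ell^1$, that $\delta(w,1/k)$ is computable, and that a disjunction is expressed by a minimum. By compactness, $\cT_w$ is empty if and only if
\[
\min_{\tau\in X}\max_{j\leq l}\Phi_j(\tau)>0
\]
for some $l$. Each of these minima can be computed to any accuracy by a finite search.

If $\cT_w$ were empty for every word that does not survive, then both the surviving words and their complement would be recursively enumerable. This contradicts Theorem~\ref{thm:slob}.
\end{proof}

We can now prove Theorem A.

\begin{theorem}\label{thm:main}
Let $w$ be as in Lemma~\ref{lem:word}, let $\tau\in\cT_w$, and let $M$ be the von Neumann algebra generated by the GNS representation of $\tau$. Then $M$ is a separable II$_1$ factor with property (T). For $s,t>0$, the factor $M^s$ embeds into $(M^t)^\cU$ if and only if $t/s$ is an integer.
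\end{theorem}

\begin{proof}
Let $u\in U(M)^S$ be the tuple of generators. By (1), $\df(u)=0$ and $z_w(u)=\omega$, so $\Pi_w(u)=1$. Inequality (2) extends by density to all $x\in M$, and shows that $M$ is a factor. Since $N_w=0$, Theorem~\ref{thm:dimension} excludes $M\cong\M_n$. Thus $M$ is a II$_1$ factor.

The tuple $u$ generates $M$ and defines a representation of the property (T) group $\langle S\mid\cR\rangle$. Applying \eqref{eq:kazhdan} to conjugation by $u$, we see that any $M$-bimodule with a unit vector almost commuting with $u$ has a non-zero central vector. This is property (T) for $M$, in the sense of Connes and Jones \cite{CJ85}.

The exponentials in (3) are $\|\cdot\|_2$-dense in the unitary group of $\M_m(M)$. As the condition in (3) is closed, it holds for all unitary tuples in $\M_m(M)$. Lifting unitaries from the ultrapower and letting $k\to\infty$, we obtain
\begin{equation}\label{eq:integer}
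v\in U(\M_m(M)^\cU)^S,\quad\df(v)=0\quad\Longrightarrow\quad m\tau_m(\Pi_w(v))\in\Z.
\end{equation}

Suppose that $\phi:M\to(M^t)^\cU$ is an embedding. Write $(M^t)^\cU=e\M_m(M)^\cU e$, where $m\tau_m(e)=t$, and put
\[
v_g=\phi(u_g)+1-e\qquad(g\in S).
\]
Then $\df(v)=0$ and $z_w(v)=\omega e+1-e$. Hence $\Pi_w(v)=e$, and \eqref{eq:integer} gives $t\in\Z$.

In general, amplifying an embedding $M^s\to(M^t)^\cU$ by $1/s$ gives an embedding $M\to(M^{t/s})^\cU$, so $t/s$ is an integer. Conversely, if $t=ns$ with $n$ an integer, then $M^s\subseteq\M_n(M^s)\cong M^t$.
\end{proof}

Two separable II$_1$ factors have the same universal theory precisely when each embeds into the ultrapower of the other. The rigidity of $M$ depends only on this theory.

\begin{corollary}\label{cor:theory}
Let $N$ be a separable II$_1$ factor with the same universal theory as $M$. Then the amplifications $N^t$, $t>0$, have pairwise distinct universal theories. Every embedding $N\to N^\cU$ has trivial relative commutant. In particular, $N$ has trivial fundamental group and does not have property Gamma.
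\end{corollary}

\begin{proof}
Embeddability into an ultrapower is transitive among separable factors, and it is preserved by amplification. So $N^s$ embeds into $(N^t)^\cU$ only if $t/s$ is an integer, which gives the first claim. A projection of trace $t\in(0,1)$ in the relative commutant of an embedding $N\to N^\cU$ would give an embedding $N\to(N^t)^\cU$, which is impossible.
\end{proof}

\section{Discussion}\label{sec:discussion}

The factor in Theorem A satisfies a computable list of inequalities valid for a family of finite-dimensional quantum expanders, but it is not a limit of matrix algebras. We close with three comments.

\subsection{Explicit examples}

Our construction is indirect. The word $w$ comes from an undecidability argument, and the trace $\tau$ from compactness. We do not know whether the conclusion of Theorem A can hold for the von Neumann algebra of an ICC group. Such a group could not be hyperlinear.

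\subsection{Relation to hyperlinearity}

Let $H$ be any finitely presented group, and let $w\neq1$ be an element which does not survive. By Theorem~\ref{thm:dimension}, every homomorphism from $G$ into the unitary group of a matrix ultraproduct sends $e_0(w-1)$ to $1$. So $G$ is not hyperlinear. The existence of non-hyperlinear groups is already a consequence of \cite{ALT26}. What Theorem A requires in addition is control of the dimension up to a factor $1+\epsilon$, at a computable tolerance. A bound with a polynomial loss in the dimension could not be expressed through the amplifications $\M_m(M)$ in condition (3).

\subsection{Model completeness}

Farah, Jekel and Pi \cite{FJP23} proved Farah's conjecture, that no II$_1$ factor has a model complete theory, for all factors $N$ such that $\M_2(N)$ embeds into $N^\cU$. Theorem A shows that this hypothesis is a real restriction. By Corollary~\ref{cor:theory}, it fails for every separable factor with the universal theory of $M$. We leave open whether the conjecture holds for these factors.

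\end{document}
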